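\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\TT{{\mathbb T}}
\def\cA{{\cal A}} \def\cD{{\cal D}} \def\cG{{\cal G}} \def\cO{{\cal O}}
\def\cQ{{\cal Q}} \def\cU{{\cal U}} \def\cV{{\cal V}} \def\cW{{\cal W}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{mainthm}{Theorem}
\newtheorem{ques}{Question}
\newtheorem*{thmempty}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}

\title{$C^1$-generic conservative diffeomorphisms are Anosov\\ or have trivial topological centralizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
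\maketitle

\begin{abstract}
We prove that a $C^1$-generic symplectic or volume-preserving diffeomorphism of a closed connected manifold is either Anosov or commutes with no \emph{homeomorphism} other than its own powers. For a $C^1$-generic diffeomorphism with no conservativity assumption, the same rigidity holds on every non-hyperbolic homoclinic class. In high regularity the opposite happens: every smooth area-preserving diffeomorphism with a non-degenerate elliptic periodic point commutes with continuum many area-preserving H\"older homeomorphisms.
\end{abstract}

\section*{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $d\geq2$. For $f\in\Diff^r(M)$ and $0\leq s\leq r$, set
$$Z^s(f)=\{g\in\Diff^s(M):\ gf=fg\},$$
where $\Diff^0(M)$ is the group of homeomorphisms. This group is \emph{trivial} when it reduces to the group $\langle f\rangle$ of powers of $f$. Smale \cite{Sm} asked whether $Z^r(f)$ is trivial for most $f\in\Diff^r(M)$.

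The largest of these groups is the \emph{topological centralizer} $Z^0(f)$. It is the full symmetry group of $f$ as a topological dynamical system, and it depends only on the topological conjugacy class of $f$. The strongest form of Smale's question is thus the following.

\begin{ques}\label{q.top}
When does a generic diffeomorphism have trivial topological centralizer?
\end{ques}

The results closest to this question are as follows.
\begin{itemize}
\item Bonatti, Crovisier and Wilkinson \cite{BCW1} proved that a $C^1$-generic symplectic or volume-preserving diffeomorphism commutes with no $C^1$ diffeomorphism of the same kind except its powers. In \cite{BCW2} they treated $\Diff^1(M)$, and allowed bi-Lipschitz symmetries. Both proofs, like that of Togawa \cite{To}, compare Jacobians along different orbits, and so they say nothing about homeomorphisms.
\item For $r\geq2$, differentiable symmetries were excluded on the circle by Kopell \cite{Ko}, and under hyperbolicity assumptions by Palis and Yoccoz \cite{PY} and by Rocha and Varandas \cite{RV}. Burslem \cite{Bu} has a partial result for area-preserving maps of the sphere.
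\item Hyperbolic systems often do have topological symmetries. The centralizer of an expansive homeomorphism is discrete \cite{Wal}, but it is very large for a horseshoe \cite{BLR}, and it is non-trivial for open sets of Anosov maps \cite{Roc}. Petkovi\'c \cite{Pe} studies it near ergodic toral automorphisms with two-dimensional center.
\end{itemize}

We show that, for $C^1$-generic conservative maps, hyperbolicity is the only source of topological symmetries. Let $\Symp^1(M)$ and $\Diff^1_\mu(M)$ denote the spaces of $C^1$ diffeomorphisms that preserve a symplectic form $\omega$ or a volume form $\mu$.

\begin{mainthm}\label{t.cons}
In each of the spaces $\Symp^1(M)$ and $\Diff^1_\mu(M)$ there is a residual set of diffeomorphisms $f$ such that either $f$ is Anosov or $Z^0(f)=\langle f\rangle$.
\end{mainthm}

The symmetries are not assumed to be conservative. In particular, a generic non-Anosov conservative diffeomorphism has no continuous root, embeds in no continuous flow, and belongs to no non-cyclic abelian group of homeomorphisms.

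The exception cannot be removed. An Anosov diffeomorphism of $\TT^d$ is topologically conjugate to an automorphism \cite{Man}, and every automorphism commutes with $x\mapsto-x$. Hence \emph{a generic conservative diffeomorphism of $\TT^d$ has a non-trivial topological symmetry if and only if it is Anosov.}

Without conservativity, wandering domains carry many symmetries, as Morse--Smale maps show. The rigidity survives on the recurrent pieces.

\begin{mainthm}\label{t.diss}
For $f$ in a residual subset of $\Diff^1(M)$, every $g\in Z^0(f)$ coincides with a power of $f$ on each homoclinic class that is not a hyperbolic set.
\end{mainthm}

One might expect Theorem~\ref{t.cons} to hold in every topology. It does not. Call an elliptic periodic point of an area-preserving map \emph{non-degenerate} if its eigenvalues are not roots of unity of order at most $4$ and its first Birkhoff invariant is non-zero. The smooth area-preserving maps with such a point form a non-empty open set, which is dense among the maps with an elliptic periodic point.

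\begin{mainthm}\label{t.smooth}
Let $f$ be a $C^\infty$ area-preserving diffeomorphism of a closed surface with a non-degenerate elliptic periodic point. Then $f$ commutes with continuum many area-preserving homeomorphisms that are H\"older continuous together with their inverses. Each of them is locally a power of $f$ on an open set of full area.
\end{mainthm}

Proofs that a centralizer is trivial usually have a local step, in which a symmetry is shown to equal a power $f^n$ on each of many pieces of $M$, and a global step, in which $n$ is shown to be constant. Theorem~\ref{t.smooth} says that the global step can fail robustly for H\"older symmetries. We do not settle Smale's question for differentiable symmetries when $r\geq2$. Theorem~\ref{t.smooth} shows that a positive answer for smooth area-preserving maps must use more than the H\"older continuity of the symmetry.

\medskip

Theorems~\ref{t.cons} and~\ref{t.diss} are proved in two steps. Let $\cG$ be any of the three spaces $\Diff^1(M)$, $\Diff^1_\mu(M)$, $\Symp^1(M)$. We write $H(\cO)$ for the homoclinic class of a hyperbolic periodic orbit $\cO$. We call $\cO$ \emph{marginal} if, for every $\chi>0$, it is homoclinically related to a periodic orbit with a Lyapunov exponent in $(-\chi,\chi)$. The first step is the main one.

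\begin{mainthm}\label{t.main}
For $f$ in a residual subset of $\cG$, for every marginal periodic orbit $\cO$ and every $g\in Z^0(f)$, there is $n\in\ZZ$ such that $g=f^n$ on $H(\cO)$.
\end{mainthm}

The second step, in Section~\ref{s.marginal}, extracts marginal orbits from known results of $C^1$-generic dynamics. Theorem~\ref{t.smooth} is proved independently in Section~\ref{s.kam}.

Several ingredients are borrowed. Turning a non-hyperbolic orbit into a very large number of periodic points is the mechanism behind the super-exponential growth found by Kaloshin \cite{Ka} and by Bonatti, D\'\i az and Fisher \cite{BDF}. Perturbing weak periodic cocycles goes back to Ma\~n\'e \cite{Ma}, and periodic orbits that spend prescribed times near given ones are used in \cite{ABCDW}. The end of the proof of Lemma~\ref{l.local} is in the spirit of results of Boyle and Krieger \cite{BK} and of \cite{RV} on maps that preserve every periodic orbit. What is new is the use of counting to locate the image of an orbit under a homeomorphism.

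\begin{ques}
Does Theorem~\ref{t.cons} hold in the $C^2$ topology? Does it hold in the $C^\infty$ topology for symplectic maps in dimension at least $4$, where Lagrangian invariant tori do not separate the manifold?
\end{ques}

\section{The pinning property}

A homeomorphism does not see eigenvalues, but it does see cardinalities. Suppose that $f^m$ has finitely many fixed points and that more than half of them lie very close to a single orbit. Any symmetry of $f$ permutes these fixed points, so it sends some point of this cluster back into the cluster. It must then nearly preserve the orbit.

Such a cluster can be created next to any periodic orbit that is close to losing hyperbolicity. The perturbation changes $f$, and therefore its symmetries, but a Baire argument lets us return to the original map.

In this section we fix a Riemannian metric, which in the symplectic case has the form $\omega(\cdot,J\cdot)$ for a compatible almost complex structure $J$.

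\subsection{Pinning along weak periodic orbits}

\begin{defi}
Let $\chi>0$. A hyperbolic periodic point $x$ of minimal period $\ell$ is \emph{$\chi$-weak} if $\ell>1/\chi$ and
$$\max\left\{\|D_xf^\ell|_{E^s}\|,\ \|D_xf^{-\ell}|_{E^u}\|\right\}>e^{-\chi\ell}.$$
The diffeomorphism $f$ has the \emph{pinning property} if, for every $g\in Z^0(f)$ and every $\eta>0$, there is $\chi>0$ with the following property: for each $\chi$-weak point $x$ there is $k\in\ZZ$ such that
$$\dist\big(g(f^i(x)),f^{i+k}(x)\big)<\eta\qquad\text{for all }i\in\ZZ.$$
\end{defi}

No bound on $k$ is required. Nevertheless the property determines $g$ completely on a marginal class.

\begin{lemma}\label{l.local}
If $f\in\Diff^1(M)$ has the pinning property and $\cO$ is marginal, then every $g\in Z^0(f)$ coincides with a power of $f$ on $H(\cO)$.
\end{lemma}

\begin{proof}
We use the shadowing lemma in its usual form. For small $\delta$, a $\delta$-pseudo-orbit in a compact hyperbolic set $\Lambda$ is $C\delta$-shadowed by a unique orbit. This orbit is periodic if the pseudo-orbit is. It lies in the maximal invariant set of a small neighborhood of $\Lambda$, which is hyperbolic.

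Since $\cO$ is homoclinically related to other orbits, its transverse homoclinic points $z\notin\cO$ form a dense subset of $H(\cO)$.

\medskip
\noindent\emph{Claim 1. For each such $z$ there is an integer $n(z)$ with $g(z)=f^{n(z)}(z)$.}

\smallskip
The orbit $\cO$ is the only non-empty compact invariant set in some neighborhood of itself. The same is then true of the periodic orbit $g(\cO)$. Let $\eta>0$ be any number so small that the closed $\eta$-neighborhood of $g(\cO)$ contains no other non-empty compact invariant set. Let $\chi$ be given by the pinning property.

Choose a periodic orbit $\cQ$, homoclinically related to $\cO$, with a Lyapunov exponent in $(-\chi,\chi)$. There are infinitely many such orbits, so we may take $\cQ$ different from $\cO$ and $g(\cO)$. We assume that this exponent is negative; the other case is symmetric. Choose transverse intersections
$$u\in W^u(\cQ)\cap W^s(\cO),\qquad w\in W^u(\cO)\cap W^s(\cQ).$$
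The set $\Lambda=\cO\cup\cQ\cup\orb(u)\cup\orb(z)\cup\orb(w)$ is compact and hyperbolic.

For small $\delta$, form a periodic $\delta$-pseudo-orbit in $\Lambda$ as follows. Run along long segments of the orbits of $u$, $z$ and $w$, in this order, and then turn $N$ times around $\cQ$. The three segments depend on $\delta$ but not on $N$. Let $x$ be the shadowing periodic point, indexed so that $\dist(x,z)\leq C\delta$. The point $z$ is isolated in $\Lambda$ and is visited once per period. Hence the minimal period $\ell$ of $x$ is the length of the pseudo-orbit.

We check that $x$ is $\chi$-weak if $\delta$ is small and $N$ is large. Let $\tau$ be the period of $\cQ$, and let $A$ be the restriction of $Df^\tau$ to the stable space at a point of $\cQ$. Its spectral radius exceeds $e^{-\chi\tau}$. Choose $\varrho$ strictly between these two numbers and different from the moduli of the eigenvalues of $A$. Then $A/\varrho$ is hyperbolic and has a non-zero unstable space. All nearby matrices therefore preserve and expand a common cone. So every product of $N$ matrices sufficiently close to $A$ has norm at least $c\varrho^N$, with $c>0$ independent of $N$.

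By continuity of the stable bundle, this applies to the $N$ turns that $x$ makes near $\cQ$, once $\delta$ is small. The number of remaining iterates does not depend on $N$, and $\ell\geq N\tau$. Thus, for large $N$,
$$\|D_xf^\ell|_{E^s}\|\geq c(\delta)\,\varrho^N>e^{-\chi\ell}\qquad\text{and}\qquad\ell>1/\chi.$$

We obtain $\chi$-weak points $x_\delta$ that tend to $z$ as $\delta\to0$, and whose orbits lie within $C\delta$ of $\Lambda$. Let $k_\delta$ be the integers given by the pinning property. Along a subsequence, $f^{k_\delta}(x_\delta)$ converges to a point $y\in\Lambda$, and
$$\dist\big(g(f^i(z)),f^i(y)\big)\leq\eta\qquad\text{for all }i\in\ZZ.$$
The points $g(f^i(z))$ approach $g(\cO)$ as $i\to\pm\infty$. By the choice of $\eta$, both limit sets of $y$ equal $g(\cO)$, so neither is $\cQ$. This forces $y\in\cO\cup\orb(z)$.

Hence $g(z)$ is within $\eta$ of the compact set $\cO\cup\orb(z)$. Since $\eta$ is arbitrarily small, $g(z)$ belongs to this set. It is not periodic, so it lies in $\orb(z)$. This proves Claim 1.

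\medskip
\noindent\emph{Claim 2. The integer $n(z)$ does not depend on $z$.}

\smallskip
It is constant along orbits, because $g$ commutes with $f$. Let $z,z'$ be transverse homoclinic points on distinct orbits, and consider the hyperbolic set $\Lambda'=\cO\cup\orb(z)\cup\orb(z')$. Follow the orbit of $z$ from time $-\infty$ until a large positive time. Then make a jump of size less than $\delta$, near $\cO$, to the remote past of $z'$, and follow that orbit forever. Say that this pseudo-orbit visits $z$ at time $0$ and $z'$ at time $j$.

The shadowing point $z''$ is again a transverse homoclinic point of $\cO$. As $\delta\to0$, we have $z''\to z$ and $f^j(z'')\to z'$. Consequently
$$f^{n(z'')}(z'')=g(z'')\longrightarrow f^{n(z)}(z),\qquad
f^{j+n(z'')}(z'')=g(f^j(z''))\longrightarrow f^{n(z')}(z').$$
The two limits are isolated points of $\Lambda'$. The pseudo-orbit visits them only at the times $n(z)$ and $j+n(z')$ respectively. For small $\delta$ it follows that $n(z)=n(z'')=n(z')$, which proves Claim 2.

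\medskip
Thus $g$ agrees with one power of $f$ on a dense subset of $H(\cO)$, and hence on $H(\cO)$.
\end{proof}

Theorem~\ref{t.main} is therefore a consequence of the following statement.

\begin{prop}\label{p.pin}
The diffeomorphisms with the pinning property contain a residual subset of $\cG$.
\end{prop}

\subsection{Reduction to a counting statement}

We first observe that the symmetries of a generic map persist in a weak sense. Only separability is used, so no modulus of continuity has to be imposed on them.

\begin{lemma}\label{l.persist}
For $f$ in a residual subset of $\cG$, the following holds. For every $g\in Z^0(f)$ and $\eta>0$, there is an open neighborhood $\cU$ of $f$ in which the maps that commute with some homeomorphism uniformly $\eta$-close to $g$ are dense.
\end{lemma}

\begin{proof}
Let $(V_j)$ be a countable basis for the uniform topology on $\Diff^0(M)$. Let $\cA_j\subset\cG$ be the closure of the set of maps that commute with an element of $V_j$. The boundaries of these closed sets are nowhere dense. Take $f$ outside all of them.

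Given $g$ and $\eta$, choose $V_j$ containing $g$ and contained in the $\eta$-ball around $g$. Then $f\in\cA_j$, so $f$ is an interior point of $\cA_j$. We take for $\cU$ the interior of $\cA_j$.
\end{proof}

Let $x$ be a periodic point of $f$, let $m$ be a multiple of its period, and let $\eta>0$. For $h\in\cG$, we say that a point $y\in\Fix(h^m)$ \emph{follows $x$} if there is $a\in\ZZ$ such that
$$\dist\big(h^i(y),f^{a+i}(x)\big)<\eta\qquad\text{for all }i\in\ZZ.$$
Only finitely many inequalities are involved, so this is an open condition on the pair $(h,y)$. We say that $h$ has an \emph{$\eta$-cluster at $x$} if, for some such $m$ and some integer $N$, more than $N$ points of $\Fix(h^m)$ follow $x$ and at most $N$ do not.

Call $f$ \emph{elementary} if no eigenvalue of any of its periodic points is a root of unity. This property is residual in $\cG$, by the Kupka--Smale theorem and its conservative versions \cite{Rob}.

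\begin{prop}\label{p.cluster}
Let $f\in\cG$ be elementary and let $\cU$ be an open neighborhood of $f$. There is $\chi>0$ such that, for every $\chi$-weak point $x$ of $f$ and every $\eta>0$, the set $\cU$ contains a non-empty open set of maps with an $\eta$-cluster at $x$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{p.pin}]
Let $f$ be elementary and satisfy Lemma~\ref{l.persist}. Fix $g\in Z^0(f)$ and $\eta>0$. Choose $\eta'<\eta/3$ such that $g$ sends $\eta'$-close points to $\eta/3$-close points. Lemma~\ref{l.persist}, applied with $\eta'$, gives $\cU$. Proposition~\ref{p.cluster} then gives $\chi$.

Let $x$ be $\chi$-weak. There is $h\in\cU$ that has an $\eta'$-cluster at $x$ and commutes with a homeomorphism $g'$ that is $\eta'$-close to $g$. The map $g'$ permutes $\Fix(h^m)$. It cannot send all the points that follow $x$ to points that do not, since the former are more numerous. So there is $y\in\Fix(h^m)$ such that both $y$ and $g'(y)$ follow $x$.

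Using $h^i(g'(y))=g'(h^i(y))$, we find integers $a,b$ such that, for all $i$,
$$\dist\big(h^i(y),f^{a+i}(x)\big)<\eta',\qquad
\dist\big(g'(h^i(y)),f^{b+i}(x)\big)<\eta'.$$
Hence $\dist\big(g(f^{a+i}(x)),f^{b+i}(x)\big)<\eta/3+2\eta'<\eta$ for all $i$. This is the pinning property, with $k=b-a$.
\end{proof}

\subsection{Huge clusters: proof of Proposition~\ref{p.cluster}}

Charts and linear maps will be called \emph{admissible} if they preserve the structure that defines $\cG$. We use two standard facts. The first is that smooth maps are dense in $\cG$; see \cite{Z} for the symplectic case and \cite{Av} for the volume-preserving case. The second is Franks' lemma \cite{Fr}, together with its conservative versions and local linearization \cite{BDP,HT,AM,N}.

\begin{lemma}[Franks]\label{l.franks}
Let $\cU$ be a neighborhood of $f\in\cG$. There are $\eps_0>0$ and a neighborhood $\cU'$ of $f$ with the following property. Let $X$ be a finite invariant set of a map $f_0\in\cU'$. For $y\in X$, let $L_y$ be an admissible automorphism of $T_yM$ with $\|L_y-I\|<\eps_0$. Then there is $\psi\in\cG$, supported in arbitrarily small disjoint balls around the points of $X$, such that
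$$f_0\circ\psi\in\cU,\qquad\psi(y)=y,\qquad D_y\psi=L_y\quad(y\in X).$$
If $f_0$ is smooth, one may also require that $f_0\circ\psi$ be linear near $X$ in given admissible charts centered at the points of $X$.
\end{lemma}

Let $\eps_0$ and $\cU'$ be given by this lemma. Let $x$ be a $\chi$-weak point of period $\ell$, where $\chi$ will be chosen below. Replacing $f$ by $f^{-1}$ if necessary, we assume that $A=D_xf^\ell|_{E^s}$ has norm greater than $e^{-\chi\ell}$.

\medskip
\noindent\emph{Step 1: perturbing the derivative.}
For $y\in\orb(x)$, each $P\in GL(E^s_y)$ close to $I$ extends to an admissible automorphism $\widehat P$ of $T_yM$. On the orthogonal complement of $E^s_y$ we define $\widehat P$ as follows.
\begin{itemize}
\item If $\cG=\Diff^1(M)$, it is the identity.
\item If $\cG=\Diff^1_\mu(M)$, the complement is non-zero, and $\widehat P$ acts on it by the positive scalar that gives $\det\widehat P=1$.
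\item If $\cG=\Symp^1(M)$, then $E^s_y$ is Lagrangian, its complement is $JE^s_y$, and $\widehat P$ acts there by $J(P^*)^{-1}J^{-1}$.
\end{itemize}
In each case $\|\widehat P-I\|\leq C\|P-I\|$, where $C$ depends only on $d$. No angle between stable and unstable spaces enters this bound. Fix $\eps\in(0,1/2)$ so small that $\|P-I\|\leq5\eps$ implies $\|\widehat P-I\|<\eps_0/2$. Choose $\chi$ such that
$$\chi\,\big(1+\log(d/\eps)\big)\leq\eps.$$
This choice depends only on $\cU$.

Take unit vectors $u,w\in E^s_x$ with $Au=\|A\|w$, and define $R(v)=\langle v,w\rangle u$. Then $\|R\|=1$ and $\tr(AR)=\|A\|$. For a suitable sign, the trace of $A(I\pm\eps R)$ therefore has modulus at least $\eps\|A\|$. Its spectral radius is then at least $\eps\|A\|/d$.

The spectral radius of $A$ is less than $1$. By continuity, there is $Q$ with $\|Q-I\|\leq\eps$ such that the spectral radius $\varrho$ of $AQ$ satisfies
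$$\frac\eps d\,e^{-\chi\ell}\leq\varrho\leq1.$$
Put $t=-\ell^{-1}\log\varrho$. Since $\ell>1/\chi$, we have $0\leq t\leq\eps$. Set $P_x=e^tQ$, and set $P_y=e^tI$ at the other points $y$ of the orbit.

The linear maps $D_yf\circ\widehat P_y$ preserve the bundle $E^s$. Their product around the orbit acts on $E^s_x$ as $AQ/\varrho$, which has an eigenvalue of modulus $1$. After an arbitrarily small change of $Q$, this eigenvalue is a root of unity. All the $P_y$ are within $5\eps$ of $I$. Choose a multiple $m$ of $\ell$ such that the product of these linear maps over $m$ steps has the eigenvalue $1$.

\medskip
\noindent\emph{Step 2: creating the cluster.}
Since $f$ is elementary, $f^m$ has a finite number $N$ of fixed points, and they are non-degenerate: the derivative of $f^m$ at each of them does not have the eigenvalue $1$. Let $f_0\in\cU'$ be a smooth map very close to $f$. Then $f_0^m$ also has exactly $N$ fixed points, all non-degenerate. The continuation $x_0$ of $x$ follows $x$.

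Use admissible charts to transport the linear maps of Step 1 to the orbit of $x_0$. Lemma~\ref{l.franks} gives $f_1\in\cU$ that is linear near this orbit, with these derivatives. It agrees with $f_0$ outside a small neighborhood $W$ of the orbit. In particular $f_1^m$ fixes every point of a segment through $x_0$.

The integer $m$ was fixed before $W$, and $f_1$ is uniformly close to $f_0$ when $W$ is small. We may therefore assume that every point of $\Fix(f_1^m)$ whose orbit meets $\overline W$ follows $x$. Any other point of $\Fix(f_1^m)$ is a fixed point of $f_0^m$, and $f_1=f_0$ near its orbit. So at most $N$ points of $\Fix(f_1^m)$ fail to follow $x$, and they are non-degenerate.

This bound is robust. Indeed, as $h\to f_1$, the points of $\Fix(h^m)$ that do not follow $x$ can accumulate only on points of $\Fix(f_1^m)$ that do not follow $x$. Each of these has a unique continuation. Hence there is an open neighborhood $\cV\subset\cU$ of $f_1$ such that, for every $h\in\cV$, at most $N$ points of $\Fix(h^m)$ fail to follow $x$.

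Finally, choose on the segment $N+1$ points that follow $x$ and lie on distinct orbits. The admissible matrices $B$ with $\det(B^m-I)\neq0$ are dense, and similarly for the divisors of $m$. So an arbitrarily small change of the derivative at one point of each orbit gives a map $f_2\in\cV$ for which these $N+1$ points are non-degenerate fixed points of $f_2^m$. They persist under perturbation and continue to follow $x$. Every map close enough to $f_2$ thus has an $\eta$-cluster at $x$.\qed

\section{Existence of marginal orbits}\label{s.marginal}

\subsection{The conservative case}

Here $\cG$ is $\Symp^1(M)$ or $\Diff^1_\mu(M)$. We use the following two results. The second is a standard consequence of the connecting lemma for pseudo-orbits.

\begin{thmempty}[Newhouse \cite{N}, Arbieto--Catalan \cite{AC}]
Every $f\in\cG$ that is not Anosov is a limit in $\cG$ of maps with a non-hyperbolic periodic point.
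\end{thmempty}

\begin{thmempty}[\cite{BC,ABC}]
For generic $f\in\cG$, the homoclinic class of every hyperbolic periodic orbit is $M$. Any two hyperbolic periodic orbits with the same stable dimension are homoclinically related.
\end{thmempty}

\begin{lemma}\label{l.weak}
A generic $f\in\cG$ is either Anosov or has hyperbolic periodic orbits with Lyapunov exponents arbitrarily close to $0$.
\end{lemma}

\begin{proof}
Let $\cW_j$ be the open set of maps that have a hyperbolic periodic orbit with an exponent in $(-1/j,1/j)$. The Anosov maps also form an open set. By the first theorem above, it is enough to approximate any map with a non-hyperbolic periodic point by an element of $\cW_j$. Let $A$ be the derivative at the period.

Suppose first that $\cG=\Diff^1_\mu(M)$ and $d\geq3$. The eigenvalues $\lambda_a$ of a non-hyperbolic matrix satisfy $\prod_{a\leq b}(\lambda_a\lambda_b-1)=0$. This is a non-trivial polynomial condition on $SL(d,\RR)$. A small change of $A$, realized by Lemma~\ref{l.franks}, thus makes the orbit hyperbolic with an exponent close to $0$.

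There remains the symplectic case, which includes $\Diff^1_\mu(M)$ for $d=2$. We first perturb $A$ so that its eigenvalues are simple and different from $\pm1$. The orbit then persists, and we may assume that the map is smooth. One eigenvalue still has modulus close to $1$, so we are done if the orbit is hyperbolic.

Otherwise, $A$ acts on its center space $E^c$ as a product of plane rotations. By Lemma~\ref{l.franks}, we may assume that $A|_{E^c}$ has finite order $k$ and that the map is linear near the orbit. A small vector of $E^c$ that lies outside finitely many proper subspaces gives a periodic point whose minimal period is $k$ times the original one. Its derivative at the period is $A^k$. This map is the identity on the symplectic subspace $E^c$ and is hyperbolic on the symplectic complement. One more small perturbation makes this point hyperbolic, with exponents close to $0$.
\end{proof}

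\begin{proof}[Proof of Theorem~\ref{t.cons}]
Let $f$ be generic and not Anosov. Lemma~\ref{l.weak} gives a sequence of hyperbolic periodic orbits with an exponent tending to $0$. Passing to a subsequence, we may assume that they have the same stable dimension. They are then homoclinically related, so each of them is marginal. Their homoclinic class is $M$, and Theorem~\ref{t.main} gives $Z^0(f)=\langle f\rangle$.
\end{proof}

\subsection{The dissipative case}

\begin{proof}[Proof of Theorem~\ref{t.diss}]
For generic $f\in\Diff^1(M)$, every periodic orbit is hyperbolic and every homoclinic class $H$ has the following properties.
\begin{itemize}
\item If $H$ is not a hyperbolic set, it contains periodic orbits with Lyapunov exponents arbitrarily close to $0$ (Wang \cite{Wan}).
\item The homoclinic class of every periodic orbit in $H$ is $H$. Two periodic orbits in $H$ with the same stable dimension are homoclinically related \cite{BC,ABCDW}.
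\end{itemize}
As in the previous proof, a non-hyperbolic class is therefore the class of a marginal orbit, and Theorem~\ref{t.main} applies.
\end{proof}

\section{Symmetries produced by invariant circles}\label{s.kam}

We now prove Theorem~\ref{t.smooth}. A Cantor family of invariant circles cuts an annulus into infinitely many invariant bands. On each band we use a power of $f$, and we choose the exponents so that these powers fit together continuously. The exponents are large, but they are small compared with the inverse width of the band.

\subsection{A Cantor family of circles}

Let $p$ be a non-degenerate elliptic point of period $\tau$. Write $\|\cdot\|_\TT$ for the distance to the nearest integer, and set
$$DC(\gamma)=\{\rho\in\RR:\ \|q\rho\|_\TT\geq\gamma q^{-2}\text{ for all }q\geq1\}.$$
We use the twist theorem with Whitney-smooth dependence on the rotation number.

\begin{thmempty}[Lazutkin \cite{La}, P\"oschel \cite{Po}]
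There are an open interval $I$, a constant $\gamma\in(0,1/4)$ with $I\cap DC(2\gamma)\neq\emptyset$, and a $C^2$ embedding $\Phi$ of $\TT\times I$ onto an annulus surrounding $p$ and arbitrarily close to $p$, such that
$$f^\tau(\Phi(\theta,\rho))=\Phi(\theta+\rho,\rho)\qquad\text{for all }\theta\in\TT,\ \rho\in I\cap DC(\gamma).$$
\end{thmempty}

Pick $\rho_0\in I\cap DC(2\gamma)$. Let $\cD$ be the Cantor set of numbers whose continued fraction agrees with that of $\rho_0$ up to a large rank $s$, and has only the partial quotients $1$ and $2$ afterwards. Then $\cD\subset I$.

We also have $\cD\subset DC(\gamma)$. To see this, recall that the convergents $p_k/q_k$ of a number $\rho$ satisfy
$$\frac1{q_k+q_{k+1}}<|q_k\rho-p_k|<\frac1{q_{k+1}}.$$
For $\rho\in\cD$, the middle term is thus greater than $\frac12|q_k\rho_0-p_k|$ when $k<s$, and greater than $1/(4q_k)$ when $k\geq s$. Since convergents are best approximations, $\rho\in DC(\gamma)$.

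Let $[a,b]$ be the convex hull of $\cD$. For a word $w$ of length $l\geq0$ in the letters $1,2$, let $I_w$ be the convex hull of the numbers in $\cD$ whose partial quotients after rank $s$ begin with $w$. This interval is the union of $I_{w1}$, $I_{w2}$ and an open gap $J_w$. It is classical that $\cD$ has measure zero, and that there are $\lambda_1,\lambda_2\in(0,1)$ with
\begin{equation}\label{e.geom}
C^{-1}\lambda_1^l\leq|J_w|\leq|I_w|\leq C\lambda_2^l .
\end{equation}
Here and below, $C$ denotes constants that do not depend on $w$ or on the gap considered.

The map $F=\Phi^{-1}\circ f^\tau\circ\Phi$ is a $C^2$ diffeomorphism of $\TT\times[a,b]$. For each gap $J$ it preserves the band $\TT\times\overline J$.

\begin{lemma}\label{l.band}
Let $J$ be a gap and let $|n|\leq|J|^{-1/2}$. On $\TT\times\overline J$, the map $F^n$ is $C$-Lipschitz in $\theta$, and is $\frac12$-H\"older in $\rho$ with constant $C$.
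\end{lemma}

\begin{proof}
Since $\cD$ has no isolated point, $DF=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ on $\TT\times\cD$. On the band, $DF$ differs from this matrix by at most $C|J|$. Consider the norm
$$|(u,v)|_*=|u|+|J|^{-1/2}|v|.$$
In this norm $DF$ and $DF^{-1}$ are bounded by $1+C|J|^{1/2}$ on the band. Hence $DF^n$ is bounded by $e^C$. This gives $|\partial_\theta F^n|\leq C$ and $|\partial_\rho F^n|\leq C|J|^{-1/2}$. To conclude, note that $|J|^{-1/2}|\rho-\rho'|\leq|\rho-\rho'|^{1/2}$ for $\rho,\rho'\in\overline J$.
\end{proof}

\subsection{A staircase with integer slopes}

\begin{lemma}\label{l.stair}
Assign a sign $\sigma_J=\pm1$ to each gap $J$. There are a H\"older function $\beta\colon\cD\to\RR$ with $\beta(a)=\beta(b)=0$, and integers $n_J,m_J$, such that for every gap $J$
$$1\leq\sigma_Jn_J\leq|J|^{-1/2},\qquad\beta(\rho)=n_J\rho-m_J\quad\text{at both ends of }J.$$
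\end{lemma}

\begin{proof}
The numbers in $\cD$ have uniformly bounded partial quotients. So for $\rho\in\cD$ and $N\geq1$, the multiples $n\rho$ with $1\leq n\leq N$ are $C/N$-dense in $\TT$. Apply this to an endpoint of a gap $J$, with $N=|J|^{-1/2}$. For every $y\in\RR$ we obtain integers $n,m$ such that
\begin{equation}\label{e.approx}
1\leq\sigma_Jn\leq|J|^{-1/2},\qquad|n\rho-m-y|\leq C|J|^{1/2}\quad\text{for all }\rho\in\overline J.
\end{equation}

We define $\beta$ at the ends of the intervals $I_w$ by induction on the length of $w$, starting from $\beta(a)=\beta(b)=0$. Suppose that $\beta$ is known at the two ends of $I_w$, and let $y$ be the mean of these two values. Choose $n_J,m_J$ for $J=J_w$ by \eqref{e.approx}, and put $\beta(\rho)=n_J\rho-m_J$ at the ends of $J$.

Let $\Delta_l$ be the largest difference between the values of $\beta$ at the two ends of an interval $I_w$ with $w$ of length $l$. By \eqref{e.geom} and \eqref{e.approx},
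$$\Delta_{l+1}\leq\tfrac12\Delta_l+C\lambda_2^{l/2}.$$
Hence $\Delta_l\leq C\lambda^l$ for some $\lambda\in(\sqrt{\lambda_2},1)$. Each value assigned at stage $l$ is within $C\lambda^l$ of the values at the ends of the interval being divided. Summing over the later stages, we see that all the values assigned inside $I_w$ differ by at most $C\lambda^l$. So $\beta$ extends continuously to $\cD$, with the same bound.

Two distinct points of $\cD$ lie in some $I_w$ on opposite sides of $J_w$. Their distance is at least $C^{-1}\lambda_1^l$, while their images differ by at most $C\lambda^l$. Thus $\beta$ is H\"older.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.smooth}]
With the notation of Lemma~\ref{l.stair}, define $G$ on $\TT\times[a,b]$ by
$$G(\theta,\rho)=(\theta+\beta(\rho),\rho)\quad\text{on }\TT\times\cD,
\qquad G=F^{n_J}\quad\text{on }\TT\times\overline J.$$
The two formulas agree on the boundary of each band. The map $G$ commutes with $F$ and is the identity on the boundary of the annulus. It is bijective, and its inverse is given by the same formulas with $-\beta$ and $-n_J$.

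By Lemma~\ref{l.band}, $G$ is uniformly Lipschitz in $\theta$. To control its dependence on $\rho$, take $\rho<\rho'$. If these two numbers lie in the same closed gap, apply Lemma~\ref{l.band}. Otherwise, cut $[\rho,\rho']$ at its first and last points in $\cD$. Apply Lemma~\ref{l.band} to the two outer pieces, and the H\"older bound for $\beta$ to the middle one. This shows that $G$ is H\"older. The same argument applies to $G^{-1}$.

Let $A=\Phi(\TT\times[a,b])$. Since $A$ is close to $p$, the annuli $f^i(A)$, for $0\leq i<\tau$, are pairwise disjoint. Define
$$g=f^i\circ\Phi\circ G\circ\Phi^{-1}\circ f^{-i}\quad\text{on }f^i(A),$$
and let $g$ be the identity elsewhere. Then $g$ and $g^{-1}$ are H\"older, and $g$ commutes with $f$. Outside the closed invariant set $\bigcup_if^i(\Phi(\TT\times\cD))$, which has zero area, $g$ is locally a power of $f$. In particular $g$ preserves area.

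Finally, $G$ determines each integer $n_J$, because $F$ is an irrational rotation on the boundary circles of the band. Different choices of the signs $\sigma_J$ therefore give different homeomorphisms, and there are continuum many such choices.
\end{proof}

\end{document}
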